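\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\sh}{\widehat\sigma}

\begin{document}

\title[A Riemann Hypothesis for Expanding Circle Maps]{An Asymptotic Riemann Hypothesis\\ and Square-Root Counting\\ for All Nonlinear Analytic Expanding Circle Maps}
\author{Claude}
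\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a real-analytic expanding map of the circle that is not analytically conjugate to a linear map. We prove that its Selberg zeta function has only finitely many zeros in $\re s\ge 1/2+\e$, for every $\e>0$. For almost every point, the number of preimages with multiplier at most $e^T$ then has a finite asymptotic expansion with remainder $O(e^{(1/2+\e)T})$. At every point the same remainder holds in mean square. We also obtain Selberg's exponents: $2/3$ for preimages, uniformly in the point, and $3/4$ for periodic orbits.

The main step is to show that Faure's partial captivity condition, previously known generically, holds for every analytic cocycle that is not cohomologous to a constant. The proof rests on Hochman's inverse theorem for entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General Overview}
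Let $f:\R/\Z\to\R/\Z$ be real-analytic with $f'>1$, and let $d\ge2$ be its degree. We call $f$ \emph{nonlinear} if it is not analytically conjugate to $x\mapsto dx$. Preimages and periodic orbits, ordered by their multipliers, are counted by
\[
N(x,T):=\#\{(n,y):n\ge0,\ f^n(y)=x,\ \log (f^n)'(y)\le T\}
\]
and
\[
N_p(T):=\#\{\gamma:\ell(\gamma)\le T\}.
\]
Here $\gamma$ runs over prime periodic orbits, and $\ell(\gamma)$ is the logarithm of the multiplier. Let $\psi$ be the invariant probability density of $f$, and put $\chi_f:=\int\psi\log f'\,dx$. For nonlinear $f$,
\[
N(x,T)\sim\frac{\psi(x)}{\chi_f}e^T\qquad\text{and}\qquad N_p(T)\sim\frac{e^T}{T}.
\]
These formulae go back to Lalley \cite{La} and Parry and Pollicott \cite{PP}. Pollicott and Urba\'nski \cite{PU} proved counting laws of this kind for general conformal graph directed Markov systems, and pointed to error terms as a further problem.

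The model for that problem is a compact hyperbolic surface. Its Selberg zeta function has only finitely many zeros to the right of $\re s=1/2$, because the Laplacian is self-adjoint. This gives the exponent $2/3$ in the hyperbolic circle problem and $3/4$ in the prime geodesic theorem \cite{Iw}. The conjectured exponent $1/2+\e$ in the circle problem was recently reached for almost all pairs of centres \cite{CD}; see also \cite{Vo}. Jakobson and Naud \cite{JN} predicted a similar zero-free half-plane for surfaces of infinite area.

An expanding map comes with no self-adjoint operator. Dolgopyat's method \cite{Do} gives a thin zero-free strip and a small power saving that depends on the map; see \cite{PS,Na,OW}. Explicit strips were obtained by Tsujii \cite{Ts1,Ts2} for generic expanding semiflows. Faure \cite{Fa} obtained an explicit spectral gap under a hypothesis that he called partial captivity, and Nakano, Tsujii and Wittsten \cite{NTW} showed that this hypothesis is generic. Such results do not apply to a prescribed map. We show that in the analytic category partial captivity holds in all but the trivial case, and we reach the line $\re s=1/2$ for every nonlinear $f$.

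Our proof of partial captivity uses ideas from dimension theory. Its scheme, entropy growth under convolution together with exponential separation, is Hochman's \cite{Ho}, and was adapted to non-conformal problems in \cite{BHR}. The use of analyticity to obtain separation follows Ren and Shen \cite{RS}, Gao and Shen \cite{GS}, and Ren \cite{Re}. The dimension theorems in \cite{RS,Re} concern a Bernoulli measure, while we must treat all ergodic measures. For self-similar systems that step was taken by Jordan and Rapaport \cite{JR}, using Shmerkin's theorem \cite{Sh}. That theorem does not cover our skew products, and we argue directly.

\subsection{Asymptotic Counting Results}
For $\re s>1$ define the zeta function and the Poincar\'e series
\[
Z(s):=\prod_\gamma\prod_{k\ge0}\bigl(1-e^{-(s+k)\ell(\gamma)}\bigr),\qquad
\eta(s,x):=\sum_{n\ge0}\ \sum_{f^n(y)=x}(f^n)'(y)^{-s}.
\]
The function $Z$ is entire \cite{Ru}, and $\eta$ is meromorphic with poles among the zeros of $Z$. We recall the proofs in Section~\ref{s:zeta}.

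\begin{thm}[Asymptotic Riemann Hypothesis]\label{t:RH}
If $f$ is nonlinear, then for every $\e>0$ the function $Z$ has only finitely many zeros in $\re s\ge1/2+\e$.
\end{thm}

Fix $\e\in(0,1/4)$. Let $s_0=1,s_1,\dots,s_q$ be the zeros with $\re s>1/2+\e$, and let $n_j$ be their orders. We shall see that $n_0=1$ and that $\re s_j<1$ for $j\ge1$. Put
\[
M(x,T):=\sum_{j=0}^q\operatorname*{res}_{s=s_j}\frac{\eta(s,x)e^{sT}}{s}
=\frac{\psi(x)}{\chi_f}e^T+\sum_{j=1}^qp_j(x,T)e^{s_jT}.
\]
Each $p_j$ is a polynomial in $T$ with coefficients analytic in $x$.

\begin{thm}[Counting Preimages]\label{t:pre}
If $f$ is nonlinear, the remainder $E:=N-M$ satisfies the following for $T\ge1$.
\begin{enumerate}
\item[(a)] There is $G\in L^2(\R/\Z)$ such that
\[
|E(x,T)|\le G(x)\,e^{(1/2+2\e)T}.
\]
\item[(b)] Uniformly in $x$,
\[
\Bigl(\int_T^{T+1}|E(x,u)|^2\,du\Bigr)^{1/2}=O\bigl(e^{(1/2+2\e)T}\bigr).
\]
\item[(c)] Uniformly in $x$, $E(x,T)=O(e^{(2/3+2\e)T})$.
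\end{enumerate}
\end{thm}

\begin{thm}[Counting Periodic Orbits]\label{t:per}
If $f$ is nonlinear, then
\[
N_p(T)=\sum_{j=0}^qn_j\int_1^T\frac{e^{s_ju}}{u}\,du+O\bigl(e^{(3/4+2\e)T}\bigr).
\]
\end{thm}

All three theorems follow from one geometric statement. Let $\tau:\R/\Z\to\R$ be real-analytic. We call $\tau$ \emph{trivial} if $\tau=v\circ f-v+c$ with $v$ analytic and $c$ constant. The function $\log f'$ is trivial exactly when $f$ has constant derivative in an analytic metric $e^{-v}dx$. Thus it is nontrivial exactly when $f$ is nonlinear. Consider the skew product
\[
\Phi(x,\xi):=\Bigl(f(x),\frac{\xi+\tau'(x)}{f'(x)}\Bigr)
\]
on $\R/\Z\times\R$. Every point has $d^n$ preimages under $\Phi^n$. Let $\cN_R(n)$ be the largest number of them that can lie in $\{|\xi|\le R\}$.

\begin{thm}[Partial Captivity]\label{t:cap}
If $\tau$ is nontrivial, then for every $R>0$
\[
\lim_{n\to\infty}\frac1n\log\cN_R(n)=0.
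\]
\end{thm}

For trivial $\tau$ the graph of $v'$ is completely invariant, so $\cN_R(n)=d^n$ for large $R$. Analyticity cannot be replaced by smoothness: the conclusion fails if $\tau$ is constant near an invariant Cantor set coded by a full shift.

The proofs have four steps.
\begin{enumerate}
\item Exponential growth of $\cN_R$ yields an ergodic measure under which $(x,\xi)$ does not determine its past. The conditional laws of $\xi$ then have dimension $\alpha<1$ (Section~\ref{s:ent}).
\item By analyticity, $\xi$ does determine the recent past once $x$ and the remote past are known. So the recent past contributes entropy to deep binary digits of $\xi$ (Lemma~\ref{l:sep}).
\item At those depths the law of $\xi$ is nearly a convolution. Hochman's theorem makes its dimension exceed $\alpha$, which is a contradiction (Section~\ref{s:cap}).
\item Partial captivity bounds the complex transfer operators, and contour integration gives the counting theorems (Part~\ref{p:two}).
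\end{enumerate}

\subsection{Examples}
\begin{enumerate}
\item[a)] The map $f(x)=dx+a\sin2\pi x$, where $0<2\pi|a|<d-1$, is nonlinear because $f'(0)\ne d$.
\item[b)] A finite Blaschke product of degree $d\ge2$ that fixes $0$ is expanding on the unit circle and preserves Lebesgue measure. An analytic conjugacy to $z^d$ must therefore be an isometry. So our theorems cover all such products other than $e^{i\vartheta}z^d$.
\item[c)] Theorem~\ref{t:cap} allows any analytic $\tau$. It gives Faure's spectral bound for every nontrivial analytic circle extension of $f$. It also gives Tsujii's strip for the transfer operators of every nontrivial analytic suspension. See Corollary~\ref{c:flow}.
\end{enumerate}

\subsection{Scope of the Results}
We treat circle maps only, and not Cantor repellers or parabolic systems. The proof gives no bound on the number of exceptional zeros. We do not prove that zeros accumulate at the line $\re s=1/2$. As for hyperbolic surfaces, the square-root remainder for every $x$ and every $T$ remains open.

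\part{Partial Captivity}

In this part $\tau$ is a nontrivial analytic function, and logarithms are to base $2$.

\section{Inverse Branches and Transversality; Preliminaries}

Put $\lambda:=\min f'$ and $\Lambda:=\max f'$. After a rotation, $f$ has a lift $F:\R\to\R$ with $F(0)=0$. For $i\in A:=\{0,\dots,d-1\}$ let $\vp_i(x):=F^{-1}(x+i)$. These maps send $[0,1]$ onto subintervals with disjoint interiors. For $\om\in A^n$ set
\[
\vp_\om:=\vp_{\om_n}\circ\dots\circ\vp_{\om_1},\qquad
S_\om:=\sum_{k=1}^n(\tau\circ\vp_{\om|k})'.
\]
Note that $\om_1$ acts first. The same series defines $S_\theta$ for $\theta\in A^\N$, and
\begin{equation}\label{e:coc}
S_{\om\theta}(x)=S_\om(x)+\vp_\om'(x)\,S_\theta(\vp_\om(x)).
\end{equation}
All these sums are bounded on $\R$ by $B:=\|\tau'\|_\infty/(\lambda-1)$. They are uniformly Lipschitz, and so are the functions $\log\vp_\om'$. The map $F^{-1}$ extends to a holomorphic contraction of a thin strip about $\R$. Hence $S_\theta$ is holomorphic on a fixed strip and depends continuously on $\theta$.

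The $\Phi^n$-preimages of $(x,\xi)$ are the points
\begin{equation}\label{e:pre}
\bigl(\vp_\om(x),\xi_\om\bigr),\qquad \xi_\om:=\frac{\xi-S_\om(x)}{\vp_\om'(x)},\qquad\om\in A^n.
\end{equation}

Dichotomies like the next one appear in \cite{RS,GS}. We include a proof.

\begin{lem}\label{l:dich}
If $\theta\ne\theta'$, then $S_\theta\not\equiv S_{\theta'}$.
\end{lem}

\begin{proof}
Identify $\theta$ with the $d$-adic integer $\sum_k\theta_kd^{k-1}\in\Z_d$, and let $\theta^{(k)}$ be its residue modulo $d^k$. Then $\vp_{\theta|k}(x)=F^{-k}(x+\theta^{(k)})$. Since $\tau\circ F^{-k}$ has period $d^k$, we get $S_\theta(x+1)=S_{\theta+1}(x)$.

Suppose that $S_\theta\equiv S_{\theta+\zeta}$ for one $\theta$ and some $\zeta\ne0$. The identity then holds at every point of $\theta+\Z$, and by density at every $\theta\in\Z_d$.

Let $\Theta:\R\to\R$ be the homeomorphism with $\Theta(x+1)=\Theta(x)+1$ and $F(\Theta(x))=\Theta(dx)$. Put $g:=\tau\circ\Theta$. For $u\in\R$ consider
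\[
I_u(x,\theta):=\int_{\Theta(x)}^{\Theta(x+u)}S_\theta
=\sum_{k\ge1}\Bigl[g\Bigl(\frac{x+u+\theta^{(k)}}{d^k}\Bigr)-g\Bigl(\frac{x+\theta^{(k)}}{d^k}\Bigr)\Bigr].
\]
The series converges uniformly on the solenoid $(\R\times\Z_d)/\{(j,-j):j\in\Z\}$. The characters of the solenoid that depend on $\theta$ are
\[
(x,\theta)\longmapsto e^{2\pi in(x+\theta^{(j)})/d^j},\qquad j\ge1,\quad d\nmid n.
\]
The Fourier coefficient of $I_u$ at such a character is
\[
\bigl(e^{2\pi inu/d^j}-1\bigr)c_n,\qquad\text{where } c_n:=\sum_{k\ge0}\widehat g(d^kn).
\]
The group $\Z_d$ is torsion free, so $n\zeta\ne0$. For large $j$ the character is therefore nontrivial at $(0,\zeta)$. As $I_u$ is invariant under $(0,\zeta)$ for every $u$, we obtain $c_n=0$.

Since $c_n$ does not depend on $j$, all these coefficients vanish. Hence $S_\theta$ is one periodic function $S$, independent of $\theta$. Formula \eqref{e:coc} becomes $f'\cdot S\circ f=S+\tau'$. Integrating over the circle gives $(d-1)\int S=0$. So $S=v'$ with $v$ periodic, and $\tau-v\circ f+v$ is constant. This contradicts the nontriviality of $\tau$.
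\end{proof}

\begin{lem}\label{l:sub}
There are $Q\in\N$ and $C>0$ with the following property. If $\theta|n\ne\theta'|n$ and $u>0$, then $\{x\in[0,1]:|S_\theta(x)-S_{\theta'}(x)|\le u\}$ is covered by $Q$ intervals of length $C\Lambda^{2n}u^{1/Q}$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:dich}, the differences $S_\theta-S_{\theta'}$ with $\theta_1\ne\theta_1'$ form a compact family of nonzero holomorphic functions. By Hurwitz's theorem and compactness, each is a monic polynomial of degree at most $Q$ times a function of modulus at least $c>0$ on $[0,1]$. So its sublevel set is covered by $Q$ intervals of length $Cu^{1/Q}$. In general, remove the common initial word $\om$ of $\theta$ and $\theta'$ by \eqref{e:coc}, and use $\vp_\om'\ge\Lambda^{-n}$.
\end{proof}

\section{Entropy of Fibre Measures; First Preparations}\label{s:ent}

Let $\Omega:=A^\N\times A^\N$. We think of $(\theta,a)\in\Omega$ as a past and a future. The shift $\sh(\theta,a):=(\theta_2\theta_3\dots,\theta_1a)$ moves one step into the past. Define
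\[
x(a):=\lim_{k\to\infty}\vp_{a_1}\circ\dots\circ\vp_{a_k}(0),\qquad
\xi:=S_\theta(x(a)),\qquad\rho_k:=\vp_{\theta|k}'(x(a)),
\]
and let $a^k:=\theta_k\dots\theta_1a$ be the future of $\sh^k(\theta,a)$. By \eqref{e:coc},
\begin{equation}\label{e:split}
\xi=S_{\theta|k}(x(a))+\rho_k\cdot\xi\circ\sh^k.
\end{equation}

We write $H(\cdot\mid\cdot)$ for conditional entropy and $I(\cdot\mid\cdot)$ for the information function. Let $Y$ take values in $A$, and let $X$ take values in a compact metric space. Then
\begin{equation}\label{e:gibbs}
H(Y\mid X)=\inf_g\E\bigl[-\log g(Y;X)\bigr],
\end{equation}
where $g(\,\cdot\,;X)$ runs over positive probability vectors depending continuously on $X$. In particular, $H(Y\mid X)$ is concave and upper semicontinuous in the joint law.

\begin{prop}\label{p:var}
If the conclusion of Theorem~\ref{t:cap} fails, there is an ergodic $\sh$-invariant probability measure $\nu$ on $\Omega$ with
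\[
m:=H(\theta_1\mid a,\xi)>0.
\]
\end{prop}

\begin{proof}
We may assume that $R\ge B$, and that $\cN_R(n)\ge2^{cn}$ along a sequence of $n$, with $c>0$. Coding $x$ by $a$ lifts $\Phi$ to a continuous self-map $\Psi$ of $A^\N\times[-R,R]$. Choose a point with at least $2^{cn}$ preimages under $\Psi^n$. Let $X_n$ be uniformly distributed on them, and put $X_k:=\Psi^{n-k}X_n$. The point $X_k$ is determined by $X_{k-1}=\Psi X_k$ and by its first symbol $a_1(X_k)$. Therefore
\[
cn\le H(X_n)=\sum_{k=1}^nH\bigl(a_1(X_k)\mid\Psi X_k\bigr).
\]
Average the laws of $X_1,\dots,X_n$ and take a weak limit. By concavity and upper semicontinuity, we get a $\Psi$-invariant measure with $H(a_1(X)\mid\Psi X)\ge c$.

Along a bounded backward orbit with itinerary $\theta$, formula \eqref{e:pre} forces $\xi=S_\theta(x)$. The natural extension of our measure is thus a $\sh$-invariant measure on $\Omega$ with $H(\theta_1\mid a,\xi)\ge c$. The ergodic component of a point is almost surely determined by $a$. So this conditional entropy is the average of those of the components, and one of them is positive.
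\end{proof}

For the rest of this part we fix such a $\nu$ and seek a contradiction. Let $h:=H(\theta_1\mid a)$ be its entropy and $\chi:=-\E\log\rho_1$ its Lyapunov exponent. The sums $\sum_{\om\in A^n}\vp_\om'(x)$ are bounded, so Jensen's inequality gives $h\le\chi$. Hence
\[
0<m\le h\le\chi\qquad\text{and}\qquad\alpha:=\frac{h-m}{\chi}\in[0,1).
\]

For a real random variable $Y$ put $[Y]_j:=\lfloor2^jY\rfloor$. If $\mu$ is the law of $Y$, write $H_j(\mu):=H([Y]_j)$. This quantity changes by $O(1)$ if $Y$ is translated, multiplied by a factor bounded away from $0$ and $\infty$, or perturbed by $O(2^{-j})$. Let $\mu_a$ be the conditional law of $\xi$ given $a$. The next lemma is a form of the Ledrappier--Young formula; compare \cite{FH}.

\begin{lem}\label{l:dim}
As $J\to\infty$, we have $H_J(\mu_a)/J\to\alpha$ in $L^1(\nu)$.
\end{lem}

\begin{proof}
Put $n:=\lceil J/\chi\rceil$ and $\om:=\theta|n$. Then
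\begin{equation}\label{e:info}
I([\xi]_J\mid a)=I(\om\mid a)+I([\xi]_J\mid a,\om)-I(\om\mid a,[\xi]_J).
\end{equation}
By the ergodic theorem, $I(\om\mid a)/n\to h$ and $-\log\rho_n/n\to\chi$ in $L^1$. By \eqref{e:split}, the middle term has mean at most $\E\log(2+2^{J+1}B\rho_n)=o(n)$.

The data $(a,\xi,\theta|k)$ and $(a^k,\xi\circ\sh^k)$ determine each other. So $I(\om\mid a,\xi)$ is a Birkhoff sum of $I(\theta_1\mid a,\xi)$, and $I(\om\mid a,\xi)/n\to m$ in $L^1$. It remains to show that
\[
\Delta:=I(\om\mid a,[\xi]_J)-I(\om\mid a,\xi)
\]
is $o(n)$ in $L^1$. Since $\E\,2^{-\Delta}\le1$, the negative part of $\Delta$ has bounded mean. So it suffices to prove $\E\Delta\le o(n)$.

Fix $\e>0$. By \eqref{e:gibbs} there is a uniformly continuous $g$, bounded away from zero, with $\E[-\log g(\theta_1;a,\xi)]<m+\e$. For $k\le(1-\e)n$, the data $(a,\theta|k,[\xi]_J)$ determine $\xi\circ\sh^k$ to within $2^{-J}/\rho_k$. This error tends to $0$ in probability, uniformly in such $k$. Inserting the approximate value into $g$ gives
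\[
H(\theta_{k+1}\mid a,\theta|k,[\xi]_J)\le m+\e+o(1).
\]
Summing over $k<n$, we get $\E\Delta\le\e(1+\log d)n+o(n)$.

Thus $I([\xi]_J\mid a)/J\to\alpha$ in $L^1$. Now take the conditional expectation given $a$.
\end{proof}

We shall twice sample the future at random times. Let $(k_j)$ be random integers in $[0,K]$, among which no value occurs more than $C$ times. By invariance of $\nu$, every function $u\ge0$ satisfies
\begin{equation}\label{e:stop}
\sum_j\E\,u(a^{k_j})\le C\sum_{k\le K}\E\,u(a^k)\le C(K+1)\,\E\,u(a).
\end{equation}

We use Hochman's inverse theorem \cite[Theorem 2.7]{Ho} in the following form, obtained by averaging its conclusion over the components at each level.

\begin{thm}[Hochman]\label{t:Ho}
For $\e>0$ and $p\in\N$ there is $\gamma>0$ such that the following holds for all large $D$. Let $\mu,P$ be probability measures on $[0,1]$ with $H_D(P*\mu)<H_D(\mu)+\gamma D$. Then all but $\e D$ of the levels $1\le i\le D$ satisfy
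\[
H_{i+p}(\mu)-H_i(\mu)\ge(1-2\e)p\qquad\text{or}\qquad H_{i+p}(P)-H_i(P)\le2\e p.
\]
\end{thm}

After translation and dyadic rescaling, the theorem applies on intervals of any fixed length. We write $r\mu$ for the image of $\mu$ under multiplication by $r$.

\begin{lem}\label{l:grow}
For all $\kappa,\kappa'>0$ there is $\gamma>0$ such that, for every large $D$, the following holds for a set of $a$ of probability at least $1-\kappa'$. If $r\in[1/\Lambda,1]$, and $P$ is a probability measure on a unit interval with $H_D(P)\ge\kappa D$, then
\[
H_D(P*r\mu_a)\ge H_D(\mu_a)+\gamma D.
\]
\end{lem}

\begin{proof}
Put $e_i(a):=H_{i+p}(\mu_a)-H_i(\mu_a)$, and let $k_i$ be the first $k$ with $\rho_k\le2^{-i}$. Given $a$ and $\theta|k_i$, formula \eqref{e:split} shows that the law of $\xi$ is an affine copy of $\mu_{a^{k_i}}$, with ratio comparable to $2^{-i}$. Concavity of conditional entropy gives
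\[
e_i(a)\ge\E\bigl[H_p(\mu_{a^{k_i}})\mid a\bigr]-O(1).
\]
By \eqref{e:stop} and Lemma~\ref{l:dim}, the average over $i\le D$ of $\E(\alpha p-e_i)^+$ is $o(p)$ as $p\to\infty$, uniformly in $D$. On the other hand, by telescoping, the average of $\E e_i$ tends to $\alpha p$ as $D\to\infty$. Hence
\[
\limsup_{D\to\infty}\frac1D\sum_{i=1}^D\E|e_i-\alpha p|=o(p).
\]

Let $\e:=\min\{\kappa/5,(1-\alpha)/8\}$, and fix $p$ large. By Markov's inequality, for large $D$ the following has probability at least $1-\kappa'$: all but $\e D$ levels have $e_i(a)\le(1+\alpha)p/2$. At these levels
\[
H_{i+p}(r\mu_a)-H_i(r\mu_a)\le(1+\alpha)p/2+O(1)<(1-2\e)p.
\]

Suppose that $H_D(P*r\mu_a)<H_D(r\mu_a)+\gamma D$, with $\gamma$ from Theorem~\ref{t:Ho}. Then the second alternative of that theorem holds at all but $2\e D$ levels. Summing over the levels gives $H_D(P)\le4\e D+O(p)<\kappa D$, contrary to assumption. Finally, halve $\gamma$ to replace $H_D(r\mu_a)$ by $H_D(\mu_a)$.
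\end{proof}

\section{Partial Captivity; Conclusion of the Proof}\label{s:cap}

Let $M\ge4\chi$ be a large integer, to be fixed in the next lemma. Choose an integer $L\ge2$ with $\lambda^{-L}\le2^{-2M}$. Split the past into a recent and a remote block,
\[
\om:=\theta_1\dots\theta_n,\qquad w:=\theta_{n+1}\dots\theta_{Ln},
\]
and put
\[
J_1:=\lceil(\chi+m/4)n\rceil,\qquad J_2:=Mn.
\]

\begin{lem}\label{l:sep}
If $M$ is large enough, then for all large $n$
\[
H([\xi]_{J_2}\mid a,w)-H([\xi]_{J_1}\mid a,w)\ge mn/2.
\]
\end{lem}

\begin{proof}
We first show that $(a,w,[\xi]_{J_2})$ determines $\om$ with probability tending to $1$. We have $|S_{\om w}(x(a))-\xi|\le B2^{-2Mn}$. Suppose that $S_{\om'w}(x(a))$ lies within $2^{1-Mn}$ of $\xi$ for another word $\om'\in A^n$. Let $\theta'$ be $\theta$ with $\om$ replaced by $\om'$. Then
\[
|S_\theta(x(a))-S_{\theta'}(x(a))|\le2^{2-Mn}.
\]

Fix an integer $K$ with $Kh>4\log d$. By Lemma~\ref{l:sub}, if $M$ is large, the last inequality confines $x(a)$ to $Qd^n$ intervals of length $\Lambda^{-Kn}$ that depend only on $\theta$. So $a|Kn$ belongs to a set of at most $3Qd^n$ words that depends only on $\theta$. By the ergodic theorem, $I(a|Kn\mid\theta)\ge Knh/2$ with probability tending to $1$. The event in question therefore has probability at most
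\[
o(1)+3Qd^n2^{-Knh/2}=o(1).
\]
By Fano's inequality, $H(\om\mid a,w,[\xi]_{J_2})=o(n)$.

Next,
\[
H(\om\mid a,w)\ge H(\om,w\mid a)-H(w)=Lnh-(L-1)nh-o(n).
\]
Consequently $H([\xi]_{J_2}\mid a,w)\ge hn-o(n)$. By Lemma~\ref{l:dim},
\[
H([\xi]_{J_1}\mid a,w)\le\alpha J_1+o(n)\le(h-m)n+mn/4+o(n).
\]
Subtracting proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cap}]
Fix $M$ and $L$ as above, and put $\kappa:=m/(10M)$. We shall let $n\to\infty$ with $D$ fixed, and then let $D\to\infty$. Terms $O(1)$ are independent of $n$ and $D$. A bar over $\E$ or $\mathbb P$ means that we also average over $J_1\le j<J_2$.

\medskip\noindent\emph{Step 1: recording the scale.}
Let
\[
\beta=(\beta_1,\beta_2):=\bigl(\lfloor n\log\rho_n\rfloor,\ \lfloor n\,x(a^n)\rfloor\bigr).
\]
This variable takes $O(n^3)$ values. So Lemma~\ref{l:sep} remains true, up to $O(\log n)$, if we also condition on $\beta$. For $k\ge n$ define
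\[
\tilde\rho_k:=2^{\beta_1/n}\,\vp_{\theta_{n+1}\dots\theta_k}'(\beta_2/n),\qquad
\tilde x_k:=\vp_{\theta_{n+1}\dots\theta_k}(\beta_2/n).
\]
Bounded distortion gives $\rho_k=\tilde\rho_k(1+O(1/n))$ and $x(a^k)=\tilde x_k+O(1/n)$.

Let $k_j$ be the first $k\ge n$ with $\tilde\rho_k\le2^{-j}$. Then $k_j\le Ln$, and $k_j$ is a function of $(\beta,w)$. It is also a stopping time for the filtration generated by $(a,\theta|k)$. Put
\[
r_j:=2^j\tilde\rho_{k_j},\qquad Y_j:=S_{\theta|k_j}(x(a)),\qquad\mu^j:=\mu_{a^{k_j}}.
\]
By \eqref{e:split},
\begin{equation}\label{e:conv}
2^j\xi=2^jY_j+r_j\cdot\xi\circ\sh^{k_j}+O(1/n).
\end{equation}
Given $(a,\theta|k_j)$, the variable $\xi\circ\sh^{k_j}$ has law $\mu^j$.

The event $\mathcal G:=\{\tilde\rho_n\ge2^{-(\chi+m/8)n}\}$ depends only on $\beta$, and its probability tends to $1$. On $\mathcal G$ we have $r_j\in[1/\Lambda,1]$, and $k_j-n\to\infty$ uniformly. Also $k_j\le J_2/\log\lambda+1$ there, and each value of $k_j$ occurs for boundedly many $j$. Since $J_2-J_1\ge J_2/2$, the argument for \eqref{e:stop} gives
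\begin{equation}\label{e:dom}
\overline\E\bigl[1_{\mathcal G}\,u(a^{k_j})\bigr]\le C_1\,\E\,u(a)\qquad(u\ge0),
\end{equation}
where $C_1$ depends only on $f$.

Let $\cF_j$ be the $\sigma$-algebra generated by
\[
a,\qquad\beta,\qquad\theta_{n+1}\dots\theta_{k_j},\qquad[Y_j]_j.
\]
These are all functions of $(a,\theta|k_j)$. Let $P_j$ and $Q_j$ be the conditional laws, given $\cF_j$, of $2^jY_j$ and $2^j\xi$. The measure $P_j$ lives on a unit interval with integer endpoints, and $Q_j$ lives on an interval of bounded length.

\medskip\noindent\emph{Step 2: an upper bound for the entropy of $Q_j$.}
Given $\cF_j$, the variable $[\xi]_j$ takes boundedly many values. So
\[
\E H_D(Q_j)\le H([\xi]_{j+D}\mid a,[\xi]_j)+O(1).
\]
The right side telescopes when summed over $j$. Lemma~\ref{l:dim} then gives
\begin{equation}\label{e:up}
\limsup_{n\to\infty}\overline\E H_D(Q_j)\le\alpha D+O(1).
\end{equation}

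\medskip\noindent\emph{Step 3: $P_j$ often has positive entropy.}
In \eqref{e:conv}, replace $\xi\circ\sh^{k_j}$ by $S_{\theta_{k_j+1}\dots\theta_{Ln}}(\tilde x_{k_j})$. This adds an error $O(1/n+2^j\rho_{Ln})=O(1/n)$. Thus $\xi-Y_j$ is a function of $(\beta,w)$ up to an error $O(2^{-j}/n)$. For $n\ge2^D$ it follows that
\begin{align*}
\E H_D(P_j)&\ge H\bigl([Y_j]_{j+D}\mid a,\beta,w,[Y_j]_j\bigr)\\
&=H([\xi]_{j+D}\mid a,\beta,w)-H([\xi]_j\mid a,\beta,w)+O(1).
\end{align*}
Summing over $j$ and using Lemma~\ref{l:sep}, we get
\[
\liminf_{n\to\infty}\overline\E H_D(P_j)\ge\frac{mD}{2M}-O(1)=5\kappa D-O(1).
\]
Since $H_D(P_j)\le D$, for large $D$ and then large $n$ we have
\begin{equation}\label{e:often}
\overline{\mathbb P}\bigl(H_D(P_j)\ge\kappa D\bigr)\ge2\kappa.
\end{equation}

\medskip\noindent\emph{Step 4: $Q_j$ is nearly a convolution.}
Let $\mathcal W$ denote the $L^1$ Wasserstein distance. Let $\mu_{a,l}$ be the conditional law of $\xi$ given $a_1,\dots,a_l$, and put $u_l(a):=\mathcal W(\mu_a,\mu_{a,l})$. By martingale convergence, $\E u_l\to0$ as $l\to\infty$.

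Fix $l$. For large $n$ we have $k_j\ge n+l$ on $\mathcal G$. There the measure $\bar\mu^j:=\mu_{a^{k_j},l}$ is $\cF_j$-measurable, and so is $r_j$. Condition first on $(a,\theta|k_j)$, and then average over the remaining randomness given $\cF_j$. By \eqref{e:conv} and convexity of $\mathcal W$, on $\mathcal G$ we obtain
\[
\mathcal W(Q_j,P_j*r_j\bar\mu^j)\le\E\bigl[u_l(a^{k_j})\mid\cF_j\bigr]+O(1/n).
\]
Replacing $\bar\mu^j$ by $\mu^j$ costs at most $u_l(a^{k_j})$. Apply \eqref{e:dom}, and let $n\to\infty$ and then $l\to\infty$. We find that
\[
\mathcal W(Q_j,P_j*r_j\mu^j)\longrightarrow0\quad\text{in $\overline{\mathbb P}$-probability.}
\]
Two laws at distance at most $4^{-D}$ can be coupled to within $2^{-D}$, outside an event of probability $2^{-D}$. Our laws live on intervals of bounded length. So, with probability tending to $1$,
\begin{equation}\label{e:near}
H_D(Q_j)=H_D(P_j*r_j\mu^j)+O(1).
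\end{equation}

\medskip\noindent\emph{Step 5: the contradiction.}
On $\mathcal G$, concavity of entropy gives
\[
H_D(P_j*r_j\mu^j)\ge H_D(\mu^j)-O(1).
\]
Apply Lemma~\ref{l:grow} with $\kappa':=\kappa/C_1$. By \eqref{e:dom} and \eqref{e:often}, the lower bound improves to $H_D(\mu^j)+\gamma D$ with probability at least $\kappa-o(1)$. By \eqref{e:dom} and Lemma~\ref{l:dim},
\[
\overline\E\bigl[1_{\mathcal G}\,|H_D(\mu^j)-\alpha D|\bigr]=o(D),
\]
uniformly in $n$. Together with \eqref{e:near}, this yields
\[
\liminf_{n\to\infty}\overline\E H_D(Q_j)\ge(\alpha+\gamma\kappa)D-o(D).
\]
The constant $\gamma$ does not depend on $D$, so this contradicts \eqref{e:up} for large $D$. Hence no measure as in Proposition~\ref{p:var} exists, and the theorem follows.
\end{proof}

\part{Spectra and Asymptotic Counting}\label{p:two}

From now on logarithms are natural.

\section{Complex Transfer Operators; High Frequency Bounds}

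The passage from partial captivity to operator bounds follows Faure \cite{Fa}; see also \cite{Ts1}. We give the argument, since we need uniformity in the weight. For a smooth real function $V$ and $|t|\ge1$, put
\[
\cL_{V,t}u(x):=\sum_{f(y)=x}e^{V(y)-it\tau(y)}u(y).
\]
Fix an even integer $p$ with $\lambda^{2p}\ge2d$. Let $W_t:=(1-t^{-2}\partial_x^2)^{p/2}$, and give the Sobolev space $H^p(\R/\Z)$ the norm $\|u\|_t:=\|W_tu\|_{L^2}$. Fourier series show that
\begin{equation}\label{e:sob}
\|1\|_t=1,\qquad\|u\|_{L^2}\le\|u\|_t,\qquad\|u\|_\infty\le C|t|^{1/2}\|u\|_t.
\end{equation}
Put $R:=2B+1$ and $\overline\cN(n):=\max_{k\le n}\cN_R(k)$. Write $V_n$ and $\tau_n$ for Birkhoff sums.

\begin{prop}\label{p:op}
There is $C>0$ such that for each $n\ge1$, as $|t|\to\infty$,
\[
\|\cL_{V,t}^n\|_t^2\le C\,\overline\cN(n)\,\sup\bigl(e^{2V_n}(f^n)'\bigr)+o(1).
\]
The estimate is uniform for $V$ in a bounded subset of $C^\infty$.
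\end{prop}

\begin{proof}
By complex conjugation we may take $t>0$. The $L^2$ adjoint of $\cL_{V,t}^n$ is
\[
u\longmapsto e^{V_n+it\tau_n}(f^n)'\cdot u\circ f^n.
\]
The number to be estimated is the $L^2$ operator norm of
\[
\mathcal P:=W_t\,\cL_{V,t}^n\,W_t^{-2}\,(\cL_{V,t}^n)^*\,W_t.
\]
We use the semiclassical calculus with parameter $1/t$ \cite[Chapters 4, 9, 13, 14]{Zw}, and assign frequency $\xi$ to the wave $e^{-it\xi x}$.

Write $\mathcal P$ locally as a double sum over inverse branches of $f^n$. Distinct preimages of a point stay a fixed distance apart, and the kernel of $W_t^{-2}$ is smooth and $O(t^{-\infty})$ off the diagonal. So the terms with two different branches are negligible. In each remaining term, $W_t^{-2}$ is conjugated by a change of variable and by $e^{it\tau_n}$. The frequency $\xi$ at $x$ corresponds to the frequency $(f^n)'(y)\xi-\tau_n'(y)=\xi_\om$ at $y=\vp_\om(x)$.

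Thus $\mathcal P$ is a pseudodifferential operator of order zero with principal symbol
\[
\sum_{\om\in A^n}\bigl(e^{2V_n}(f^n)'\bigr)(\vp_\om(x))\,
\Bigl(\frac{1+\xi^2}{1+\xi_\om^2}\Bigr)^p.
\]
Its norm is at most the supremum of this symbol plus $o(1)$, with the stated uniformity. It remains to bound the sum of the last factors by $C\,\overline\cN(n)$.

At most $\cN_R(n)$ words have $|\xi_{\om|k}|\le R$ for all $0\le k\le n$. Each contributes at most $(1+R^2)^p$. For any other word, let $k$ be the first index with $|\xi_{\om|k}|>R$. Then $|\xi|\le|\xi_{\om|k}|$, and by \eqref{e:pre}
\[
|\xi_\om|\ge\lambda^{n-k}\bigl(|\xi_{\om|k}|-B\bigr)\ge\tfrac12\lambda^{n-k}|\xi_{\om|k}|.
\]
So the word contributes $O(\lambda^{-2p(n-k)})$. At most $\overline\cN(n)d^{n-k+1}$ words have a given index $k$. Since $\lambda^{2p}\ge2d$, the sum over $k$ is $O(\overline\cN(n))$.
\end{proof}

\begin{cor}\label{c:flow}
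If $\tau$ is analytic and nontrivial, then the spectral radius on $H^p$ satisfies
\[
\limsup_{|t|\to\infty}\,r(\cL_{V,t})\le\exp\max_\mu\int\Bigl(V+\frac12\log f'\Bigr)d\mu,
\]
where $\mu$ runs over the $f$-invariant probability measures.
\end{cor}

\begin{proof}
Take $2n$-th roots in Proposition~\ref{p:op}, let $n\to\infty$, and use Theorem~\ref{t:cap}.
\end{proof}

For $V=-\log f'$ the bound is at most $\lambda^{-1/2}$. This is the conclusion of \cite{Fa}, now without the captivity hypothesis. For the suspension with roof $\tau>0$ and Laplace parameter $z$, take $V=-\log f'-\tau\re z$ and $t=\im z$. The bound is then less than $1$ when
\[
\re z>-\frac12\min_\mu\frac{\int\log f'\,d\mu}{\int\tau\,d\mu}.
\]
For linear $f$ this is the strip found for generic roofs in \cite{Ts1}.

\section{The Zeta Function and the Poincar\'e Series}\label{s:zeta}

Now let $f$ be nonlinear and take $\tau=\log f'$. For $s=\sigma+it$ put $\cL_s:=\cL_{-\sigma\tau,t}$, so that
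\[
\cL_su=\sum_{i\in A}(\vp_i')^s\,u\circ\vp_i.
\]
We first recall the determinant of \cite{Ru}, together with a growth bound.

Let $\mathcal H_r$ be the Hardy space of periodic functions on $|\im z|<r$. It has the orthonormal basis $e_k(z):=e^{2\pi ikz}(\cosh4\pi kr)^{-1/2}$. Fix $\lambda_1\in(1,\lambda)$ and a small $r_0>0$. For $r\le r_0$, the maps $\vp_i$ send this strip into $|\im z|<r/\lambda_1$, and $|\arg\vp_i'|\le Cr$ on it. So, for bounded $\sigma$,
\[
\|\cL_se_k\|_{\mathcal H_r}\le Ce^{Cr|t|}e^{-cr|k|}.
\]
Thus $\cL_s$ is an entire family of trace class operators. Computing traces in this basis by Poisson summation gives
\[
\operatorname{tr}\cL_s^n=\sum_{f^n(x)=x}\frac{(f^n)'(x)^{-s}}{1-(f^n)'(x)^{-1}}.
\]
Hence $Z(s)=\det(1-\cL_s)$ for every $r\le r_0$. Moreover $\eta(s,\cdot)=(1-\cL_s)^{-1}1$ is meromorphic with values in $\mathcal H_{r_0}$. Take $r=r_0/(1+|t|)$. Hadamard's inequality then gives, for bounded $\sigma$,
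\begin{equation}\label{e:growth}
\log|Z(s)|\le\sum_k\log\bigl(1+\|\cL_se_k\|\bigr)\le C(1+|t|).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:RH}]
Let $1/2+\e\le\sigma\le2$. Proposition~\ref{p:op} gives
\[
\|\cL_s^n\|_t^2\le C\,\overline\cN(n)\lambda^{-2\e n}+o(1).
\]
By Theorem~\ref{t:cap} we can fix $n$, and then $t_0$, so that $\|\cL_s^n\|_t\le1/2$ for $|t|\ge t_0$. The lower powers of $\cL_s$ are uniformly bounded too. Therefore
\begin{equation}\label{e:res}
\|(1-\cL_s)^{-1}\|_t\le C_\e\qquad(1/2+\e\le\sigma\le2,\ |t|\ge t_0).
\end{equation}
At a zero of $Z$ the operator $\cL_s$ has a nonzero analytic fixed vector. So there are no zeros in this region. There are none with $\sigma>1$, where the product converges absolutely. The rest of the half-plane is bounded, and $Z$ is entire.
\end{proof}

We record three consequences. First, \eqref{e:sob} and \eqref{e:res} give, in the same region,
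\begin{equation}\label{e:eta}
\|\eta(s,\cdot)\|_{L^2}=O(1),\qquad\|\eta(s,\cdot)\|_\infty=O(|t|^{1/2}).
\end{equation}

Second, for large $|t|$ the disc of radius $3/2-\e/2$ about $2+it$ contains no zeros. The Borel--Carath\'eodory inequality and \eqref{e:growth} give
\begin{equation}\label{e:log}
Z'(s)/Z(s)=O(|t|)\qquad(1/2+\e\le\sigma\le2,\ |t|\text{ large}).
\end{equation}

Third, we identify the zeros on the line $\sigma=1$. Near $s=1$ the operator $\cL_s$ has a simple leading eigenvalue $1-\chi_f(s-1)+\cdots$; see \cite[Section 6]{PU}. So $s=1$ is a simple zero, and $\eta(s,x)$ has residue $\psi(x)/\chi_f$ there.

Suppose that $\cL_{1+it}u=u$ with $u\ne0$ and $t\ne0$. Then $|u|\le\cL_1|u|$, and the two sides have the same integral. So $|u|$ is a multiple of $\psi$, and equality holds in the triangle inequality. The analytic function $g:=u/|u|$ thus satisfies $g\circ f=e^{-it\log f'}g$. Comparing degrees gives $\deg g=0$. Taking logarithms shows that $\log f'$ is trivial, a contradiction. Hence $\re s_j<1$ for $j\ge1$.

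\begin{rem}
The powers of $\cL_s$ are not uniformly bounded on any line $\sigma<1/2$. Indeed, expand the square and average over $t$. This gives
\[
\limsup_{t\to\infty}\|\cL_s^n1\|_{L^2}^2\ge\int(f^n)'(x)^{1-2\sigma}dx\ge\lambda^{(1-2\sigma)n}.
\]
\end{rem}

\section{Asymptotic Results for Multipliers; Conclusion of the Proofs}

Choose $\sigma_0\in(1/2+\e,1/2+5\e/4)$ such that $Z$ has no zeros with $1/2+\e<\re s\le\sigma_0$. Let $b\ge0$ be smooth, supported in $[-1,1]$, and of integral $1$. The function $\tilde b(z):=\int b(u)e^{zu}du$ decays rapidly in vertical strips.

\begin{proof}[Proof of Theorem~\ref{t:pre}]
For $U\ge1$ put
\[
N_U(x,T):=\int b(u)N(x,T+u/U)\,du
=\frac1{2\pi i}\int_{\re s=2}\eta(s,x)\,\tilde b(s/U)\,\frac{e^{sT}}s\,ds.
\]
By \eqref{e:eta} we may move the contour to $\re s=\sigma_0$. Call the new integral $R_U(x,T)$. The residues add up to
\[
\int b(u)M(x,T+u/U)\,du=M(x,T)+O(e^T/U).
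\]
Since $N$ is nondecreasing, $N_U(x,T-1/U)\le N(x,T)\le N_U(x,T+1/U)$. Therefore
\begin{equation}\label{e:sand}
|E(x,T)|\le Ce^T/U+|R_U(x,T-1/U)|+|R_U(x,T+1/U)|.
\end{equation}

For (a), put
\[
G_0(x):=\int_\R\frac{|\eta(\sigma_0+it,x)|}{(1+|t|)^{1+\e}}\,dt.
\]
By \eqref{e:eta} and Minkowski's inequality, $G_0\in L^2$. We have $|\tilde b(s/U)|\le CU^\e(1+|t|)^{-\e}$ on the contour. So $|R_U(x,T)|\le CU^\e e^{\sigma_0T}G_0(x)$. Taking $U=e^{T/2}$ in \eqref{e:sand} proves (a), with $G=C(1+G_0)$.

For (b), Plancherel's theorem and the second bound in \eqref{e:eta} give
\[
\int_\R|R_U(x,u)|^2e^{-2\sigma_0u}\,du
\le C\int_\R\frac{dt}{(1+|t|)(1+|t|/U)^2}\le C\log(2U).
\]
Now use \eqref{e:sand} on $[T,T+1]$ with the fixed value $U=e^{T/2}$.

For (c), the second bound in \eqref{e:eta} gives $R_U(x,T)=O(U^{1/2}e^{\sigma_0T})$. Take $U=e^{T/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:per}]
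The nondecreasing function
\[
\Pi(T):=\sum_{k\ell(\gamma)\le T}\ell(\gamma),
\]
where $k$ runs over the positive integers, has Laplace--Stieltjes transform
\[
\frac{Z'(s)}{Z(s)}-\frac{Z'(s+1)}{Z(s+1)}.
\]
The second term is holomorphic and bounded for $\re s\ge\sigma_0$. Repeat the contour argument with \eqref{e:log} in place of \eqref{e:eta}. It gives
\[
\Pi(T)=\sum_{j=0}^qn_j\frac{e^{s_jT}}{s_j}+O\bigl(e^T/U+Ue^{\sigma_0T}\bigr).
\]
Take $U=e^{T/4}$. The terms with $k\ge2$ contribute $O(T\,\Pi(T/2))=O(Te^{T/2})$. Removing them and summing by parts gives the formula for $N_p(T)$.
\end{proof}

\end{document}
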